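\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\sg}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\arccosh}{\operatorname{arccosh}}

\title{Invariant Tori in the Stochastic Layer and the failure of Chirikov's conjecture}
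\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a pendulum weakly coupled to a rotor,
$$
H_\eps=\frac{I^2}{2}+\frac{p^2}{2}+\cos q-1+\eps H_1 .
$$
Choose an initial condition uniformly among the points with $(p,q)$ within $\sqrt\eps$ of the saddle and $I$ within $\eps$ of $I^*$. Chirikov's conjecture, in the form given to it by Kaloshin, Zhang and Zhang, says that for generic $H_1$ the action converges to a diffusion process on the time scale $\eps^{-2}\log\eps^{-1}$.

We disprove this conjecture. For \emph{every} smooth $H_1(p,q,\varphi,t)$ and almost every large $I^*$, a fixed positive fraction of these initial conditions lies on invariant tori, along a sequence $\eps\to0$. Hence no time scale gives a diffusion limit. The same holds for Arnold's example at almost every small $I^*$, and for an open class of perturbations at almost every $I^*$. Multiplying the radius $\sqrt\eps$ by a small constant does not help. If it is multiplied by a large constant, then for every perturbation and every Diophantine $I^*$ the fraction is close to one for all small $\eps$. The general results hold for any number of rotors.
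\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation: Arnold diffusion as a random process}

The actions of an integrable Hamiltonian system are constant. By KAM theory, most of them stay nearly constant forever after a small perturbation. With more than two degrees of freedom the surviving tori do not separate the energy levels. Arnold \cite{Arn} gave an example in which some orbits pass between the tori and change their action by an amount of order one. Chirikov \cite{Ch} named this \emph{Arnold diffusion}, because his computations suggested that the action of a typical orbit near a separatrix performs a random walk.

Drifting orbits have since been constructed in great generality, see \cite{CY,DLS,T04}. These constructions select special orbits. They do not tell whether the word ``diffusion'' is correct for an initial condition chosen at random.

\subsection{A priori unstable systems and Chirikov's conjecture}

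The standard setting for this question is the Hamiltonian
\begin{equation}\label{H}
H_\eps=\frac{|I|^2}{2}+\frac{p^2}{2}+\cos q-1+\eps H_1(p,q,I,\varphi,t),
\end{equation}
where $q,\varphi,t$ are angles. \emph{Arnold's example} has one rotor and
$$
H_1=(\cos q-1)(\cos\varphi+\cos t).
$$
An orbit in the stochastic layer makes one excursion along a separatrix of the pendulum in time about $\log\eps^{-1}$. Each excursion changes $I$ by $O(\eps)$. Treating these changes as independent leads to the following statement, for one rotor.

\begin{conj}[{\cite[Conjecture 1.1]{KZZ}}, after \cite{Ch}]\label{conj}
Distribute the initial condition uniformly on the set $\{p^2+q^2\le\eps,\ |I-I^*|\le\eps\}\times\T^2$. For generic $H_1$ there are smooth functions $b$ and $\sg>0$ such that, for each $s>0$, the law of $I(s\eps^{-2}\log\eps^{-1})$ converges weakly as $\eps\to0$ to the law of $X_s$, where
$$
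dX_s=b(X_s)\,ds+\sg(X_s)\,dB_s,\qquad X_0=I^*.
$$
\end{conj}

\subsection{Random iteration and invariant laminations}

The work towards Conjecture \ref{conj} replaces Lebesgue measure by other measures. Castej\'on and Kaloshin \cite{CK} proposed random compositions of nearly integrable cylinder maps as a model; see also \cite{CGK}. For an open class of trigonometric perturbations, Kaloshin, Zhang and Zhang \cite{KZZ} realized this model on a normally hyperbolic lamination, using the expansion in \cite{GKZ}. They obtained a diffusion limit for a Bernoulli measure, away from resonances.

Guardia, Kaloshin, Mart\'in and Roldan \cite{GKMR} recently carried out this program at the $3:1$ Kirkwood gap, under hypotheses checked numerically. Random walks in nearly integrable systems were constructed earlier by Marco and Sauzin \cite{MS}. Capi\'nski and Gidea \cite{CG} found, in the three-body problem, sets of initial conditions that realize a prescribed Brownian motion with drift. In all these results the initial conditions form a set of zero or vanishing volume.

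\subsection{KAM stability near separatrices}

Stable motions inside chaotic zones are well known in one and a half degrees of freedom. Treschev \cite{T98} estimated the width of the stochastic layer there. Sim\'o and Treschev \cite{ST} found stability islands with area of the order of the area of a lobe, and theirs is the closest earlier result to ours. For slowly varying systems see \cite{NST}. The authors of \cite{CK} mention that stable and diffusive orbits coexist, and leave open which kind dominates.

These planar results do not decide Conjecture \ref{conj}. With a rotor present, invariant curves of the pendulum no longer confine anything. A planar island is forced by the rotor with a strength that does not tend to zero relative to its size, while the twist of the rotor, on the scale of the layer, does tend to zero. KAM tori near separatrices in higher dimension are studied in \cite{MNT,BC}. We do not know of an earlier result that reaches the distance $O(\eps)$ from the separatrices of \eqref{H}.

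\section{The model and statement of the main results}

Let $\T=\R/2\pi\Z$, $d\ge1$ and $n=d+1$. We study \eqref{H} with $(I,\varphi)\in\R^d\times\T^d$ and $H_1\in C^\infty$. Write
$$
\theta=(\varphi,t)\in\T^n,\qquad \nu(I)=(I,1).
$$
We call $I^*$ \emph{Diophantine} if $|k\cdot\nu(I^*)|\ge\gamma^*|k|^{-\tau^*}$ for some $\gamma^*,\tau^*>0$ and all $k\in\Z^n\setminus\{0\}$. Almost every $I^*$ is Diophantine with $\tau^*=n$.

The separatrices of the pendulum are
$$
(p,q)=\Gamma_\sg(s)=\sg\,(2/\cosh s,\ 4\arctan e^s),\qquad\sg=\pm .
$$
Their \emph{Melnikov potentials} are
$$
M_\sg(I,\theta)=\int_\R\big[H_1(\Gamma_\sg(s),I,\theta+s\nu(I))-H_1(0,0,I,\theta+s\nu(I))\big]\,ds .
$$

Given $I^*$ and $R>0$, let $\mu_\eps$ be normalized Lebesgue measure on
$$
\mathcal D_\eps=\{p^2+q^2\le R^2\eps,\ \ |I-I^*|\le\eps\}\times\T^n .
$$
Conjecture \ref{conj} is about $d=1$ and $R=1$. Let $\cK_\eps$ be the union of the bounded orbits that satisfy
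$$
|I(t)-I(t')|\le\eps\log\eps^{-1}\qquad\text{for all }t,t'\in\R .
$$
All the points of $\cK_\eps$ that we construct lie on quasi-periodic invariant tori.

We call $I^*$ \emph{$c$-trapping} if $\mu_\eps(\cK_\eps)\ge c$ for a set of values of $\log\eps^{-1}$ of positive upper density in $\R_+$. In particular, this inequality then holds along a sequence $\eps\to0$. Finally, put
$$
\mathcal I_L=\{I:\ |j\cdot I|\ge L\ \text{ for all }j\in\Z^d,\ 0<|j|\le L\}.
$$
For one rotor and $L\ge1$ this is the set $\{|I|\ge L\}$.

\begin{thm}\label{main}
Let $R>0$ be arbitrary.
\begin{itemize}
\item[(a)] For every smooth $H_1(p,q,\varphi,t)$ there are $L,c>0$ such that almost every $I^*\in\mathcal I_L$ is $c$-trapping.
\item[(b)] For every smooth $f(p,q,t)$ there are $l,\delta,c>0$ with the following property. If $H_1=f+g(p,q,\varphi,t)$ and $\|g\|_{C^l(\{|p|\le2\})}\le\delta$, then almost every $I^*\in\R^d$ is $c$-trapping.
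\item[(c)] For Arnold's example there are $L,c>0$ such that almost every $I^*$ with $|I^*|\le1/L$ or $|I^*|\ge L$ is $c$-trapping.
\end{itemize}
\end{thm}

\begin{thm}\label{wide}
Let $I^*$ be Diophantine and $\eta>0$. There are $l,\delta>0$ such that, for every smooth $H_1(p,q,I,\varphi,t)$ and every $R>0$,
$$
\max_\sg\|M_\sg(I^*,\cdot)\|_{C^l}\le\delta R^2
\quad\Longrightarrow\quad
\liminf_{\eps\to0}\mu_\eps(\cK_\eps)\ge1-\eta .
$$
In particular, $\lim_{R\to\infty}\liminf_{\eps\to0}\mu_\eps(\cK_\eps)=1$ for every $H_1$.
\end{thm}

\begin{cor}\label{cor}
Conjecture \ref{conj} is false. Its conclusion fails
\begin{itemize}
\item[(i)] for every smooth $H_1(p,q,\varphi,t)$, at almost every large $I^*$;
\item[(ii)] at every Diophantine $I^*$, for all $H_1$ in a $C^l$ neighbourhood of zero, for some finite $l$.
\end{itemize}
It also fails if $s\eps^{-2}\log\eps^{-1}$ is replaced by any other time $t_\eps$.
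\end{cor}

\begin{proof}
In both cases $\mu_\eps(\cK_\eps)\ge c>0$ along a sequence $\eps\to0$. On $\cK_\eps\cap\mathcal D_\eps$ the action tends to $I^*$, uniformly in time. So a weak limit of the law of $I(t_\eps)$ has an atom of mass at least $c$ at $I^*$. A diffusion with smooth coefficients and $\sg>0$ has no atoms at positive times.
\end{proof}

\begin{itemize}
\item One can read Conjecture \ref{conj} with either $H_1$ or $I^*$ chosen first. Corollary \ref{cor} refutes both readings. It does so whether ``generic'' refers to $C^r$, smooth, analytic or trigonometric perturbations.

\item Theorem \ref{main}(a) has no non-degeneracy hypothesis, and $R$ may be arbitrarily small. Thus the obstruction is present deep inside the layer, and not only at its boundary.

\item The perturbations treated in \cite{KZZ} have the form $(\cos q-1)f(t)+ag(q,\varphi,t)$ with $a$ small. For small $a$ they are covered by Theorem \ref{main}(b). So the diffusion limit on the lamination does not describe Lebesgue measure, even for these systems.

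\item In Arnold's example the change of $I$ during an excursion has its largest amplitude at $I=0$. By Theorem \ref{main}(c), trapping is therefore not caused by weak coupling to the rotor.

\item We do not determine what happens outside $\cK_\eps$. The version of the conjecture in which only a positive fraction of $\mathcal D_\eps$ is required to diffuse \cite[Remark 1.1]{KZZ} is not refuted. Theorem \ref{wide} shows only that this fraction must tend to zero with $H_1$. We also leave open radii $o(\sqrt\eps)$, and Arnold's example with $R=1$ and $1/L<|I^*|<L$. The constants $c$ and $L$ are not computed.
\end{itemize}

\section{Strategy of the proof}

\subsection{The separatrix map}

Let $\eps W$ be the energy of the pendulum and put
$$
\al=\log(32/\eps).
$$
To leading order, one excursion along $\Gamma_\sg$ acts by
\begin{equation}\label{limit}
W'=W+\nu\cdot\pa_\theta M_\sg(\theta),\qquad
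\theta'=\theta+(\al-\log|W'|)\,\nu ,
\end{equation}
with $\nu=\nu(I)$. This is the separatrix map of \cite{ZF,Ch,T02}. The set $\mathcal D_\eps$ corresponds to $|W|\le R^2/2$. The map \eqref{limit} does not become integrable as $\eps\to0$. It depends on $\eps$ only through the translation $\al\nu$.

\subsection{Two types of invariant tori}

Where $|W|$ is large compared with $M_\pm$, the map \eqref{limit} is close to a twist map. This gives \emph{rotational tori} and Theorem \ref{wide}.

If $M_+$ depends on $t$ only, then \eqref{limit} reduces to a planar map. A topological argument shows that, unless $M_+$ is constant, this map has elliptic orbits of period two that come arbitrarily close to $W=0$, for suitable $\al$. We show that \emph{island tori} around these orbits survive when $M_+$ depends weakly on $\varphi$. For large $I^*$ this dependence is always weak, which gives Theorem \ref{main}.

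\subsection{The missing twist}

On the scale $\eps$ of the layer, the twist in the direction of $I$ is of order $\eps\al$. The perturbation is small, but of fixed size. We therefore use KAM theory with counterterms \cite{Mo,F} and treat the action as a parameter.

This gives tori on the scale $1/\al$ in $I$, whereas we need them in a window of width $\eps$. The gap is closed by a rigidity of \eqref{limit}: the angles move only in the direction $\nu$. It forces the frequencies in the window to lie polynomially close to a known line.

In the islands we also use $\al$ as a parameter in place of a twist condition, an idea familiar from Herman's work \cite{F,FK}. This is why no genericity is needed.

\subsection{Plan of the rest of the paper}

Section \ref{sec:nf} derives the separatrix map and relates $\mu_\eps$ to volume on a section. Section \ref{sec:kam} contains the KAM argument. Section \ref{sec:tori} treats the two types of tori and proves the theorems. Appendix \ref{app:res} estimates resonant sets, and Appendix \ref{app:mel} estimates Melnikov potentials at large actions.

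We write $O_l(\cdot)$ and $o_l(1)$ for estimates that also hold for the derivatives up to order $l$ in all variables and parameters. The parameter $\eps$ is always differentiated through $\pa_\al=-\eps\pa_\eps$. Lebesgue measure is denoted by $|\cdot|$.

\section{The normal form and the separatrix map}\label{sec:nf}

Fix a Diophantine $I^*$ and put $\nu^*=\nu(I^*)$. In this section constants may depend on $H_1$, $I^*$ and $R$.

Let $E$ be conjugate to $t$, and put $J=(I,E)$ and $\cH=E+H_\eps$. We identify the phase space with the level $\{\cH=0\}$. Lebesgue measure is then its Liouville measure.

By the isochore Morse lemma \cite{CV}, near the saddle there are symplectic coordinates $(x,y)$, with linear part $\big((p+q)/\sqrt2,\,(p-q)/\sqrt2\big)$, in which the energy of the pendulum is $g(xy)$. Here $g(0)=0$ and $g'(0)=1$. Fix a small $x_0>0$ and let
$$
U=\{|x|,|y|\le2x_0,\ |I-I^*|\le1\}.
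$$
Let $\mathfrak a$ be the ideal generated by $xy$ and the components of $I-I^*$ in the ring of smooth functions of $(x,y,I,\theta)$.

\subsection{The normal form}

Normal forms of the following kind go back to \cite{CGa,T02}. We give the short proof of the version we need.

\begin{thm}\label{nf}
For every $N\ge1$ there is a Hamiltonian diffeomorphism $\Phi_\eps$, smooth in $\eps$ and with $\Phi_0=\id$, such that on $U$
$$
\cH\circ\Phi_\eps=h_\eps(J)+g_\eps(xy,I)+\mathcal R_\eps,\qquad
\mathcal R_\eps=\sum_{j=1}^N\eps^jr_j+\eps^{N+1}r .
$$
Here $r_j\in\mathfrak a^N$, $h_\eps=E+|I|^2/2+O(\eps)$ and $g_\eps(w,I)=g(w)+O(\eps w)$. All corrections are smooth and independent of $E$. The coefficient of $\eps$ in $\cH\circ\Phi_\eps$ has the same Melnikov potentials as $H_1$.
\end{thm}

\begin{proof}
Let $\cL$ be the derivative along the unperturbed flow. Near the saddle,
$$
\cL=g'(xy)(x\pa_x-y\pa_y)+\nu(I)\cdot\pa_\theta .
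$$
We claim that for every smooth $f$ there are a smooth $u$ and a polynomial $\bar f(xy,I)$ such that $\cL u=f-\bar f$ modulo $\mathfrak a^N$, on a neighbourhood of $U$.

Modulo $\mathfrak a$, the operator $\cL$ acts as $x\pa_x-y\pa_y+\nu^*\cdot\pa_\theta$. Also, modulo $\mathfrak a$,
$$
f=f_0(\theta)+f_1(x,\theta)+f_2(y,\theta),\qquad f_1(0,\theta)=f_2(0,\theta)=0 .
$$
Solve $\nu^*\cdot\pa_\theta u_0=f_0-\langle f_0\rangle$ by Fourier series, and put
$$
u=u_0+\int_{-\infty}^0f_1(e^sx,\theta+s\nu^*)\,ds-\int_0^\infty f_2(e^{-s}y,\theta+s\nu^*)\,ds .
$$
The integrals converge with all derivatives. This proves the claim for $N=1$. Since $\cL$ annihilates the generators of $\mathfrak a$, the general case follows by applying this step repeatedly to the coefficients of the error.

Now take $j=1,\dots,N$ in turn. Let $f$ be the current coefficient of $\eps^j$ in the Hamiltonian. Let $u_j$ be the solution above, extended by a cutoff equal to one near $U$. The time-one map of $\eps^ju_j$ leaves lower orders unchanged and replaces $f$ by $f-\cL u_j$. The terms $\eps^j\bar f(0,I)$ go into $h_\eps$, and the remaining parts of $\eps^j\bar f$ go into $g_\eps$.

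The new coefficient of $\eps$ is $H_1-\cL u_1$. The Melnikov potentials of $\cL u_1$ vanish, since the integrand is the derivative of a function that tends to zero as $s\to\pm\infty$.
\end{proof}

\subsection{The return map}

From now on we use the coordinates of Theorem \ref{nf}. Define $s_0$ by $x_0=4\sqrt2\,e^{-s_0}$. Then $\Gamma_\sg(-s_0)$ lies on $\{x=\sg x_0\}$ and $\Gamma_\sg(s_0)$ lies on $\{y=\sg x_0\}$.

Let $\Sigma_\sg$ be the part of $\{x=\sg x_0,\ \cH=0\}$ near the separatrix. The pair $(\theta+s_0\nu(I),J)$ is a system of symplectic coordinates on it, which we denote again by $(\theta,J)$. Put
$$
W=-h_\eps(J)/\eps .
$$
Then $(\theta,I,W)$ are also coordinates on $\Sigma_\sg$, and $d\theta\,dJ=\eps\,d\theta\,dI\,dW$.

For $I_0$ near $I^*$, let $J_0=(I_0,E_0)$ satisfy $h_\eps(J_0)=0$, and write $J=J_0+\eps Y$. For bounded $Y$ we have
\begin{equation}\label{WY}
W=-\nu(I_0)\cdot Y+O_l(\eps).
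\end{equation}

\begin{lem}\label{sm}
Fix $l$ and $C_0$, and take $N$ large. For small $\eps$ there is an exact symplectic map $\cS:(\sg,\theta,J)\mapsto(\sg',\theta',J')$ with the following properties. It is defined for $I$ in a fixed neighbourhood of $I^*$, $|W|\le C_0$ and $|W'|\ge1/C_0$.
\begin{itemize}
\item[(i)] Where $|I-I^*|\le\sqrt\eps/2$, it is the return map of the flow to $\Sigma_+\cup\Sigma_-$. The action varies by $O(\eps)$ between two returns.
\item[(ii)] We have $\sg'=\sg\operatorname{sgn}W'$ and, for $|Y|\le C_0$,
\begin{align}
Y'&=Y-\mathcal M_\sg(I_0,\theta)+O_l(\eps),\label{smY}\\
\theta'&=\theta+(\al-\log|W'|)\,\nu(I_0)+O_l(\eps\al).\label{smT}
\end{align}
Here $\mathcal M_\sg$ is smooth and independent of $\eps$, and $\mathcal M_\sg(I^*,\theta)=\pa_\theta M_\sg(I^*,\theta)$. The remainders are estimated in the variables $(\theta,Y,I_0,\al)$.
\end{itemize}
\end{lem}

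\begin{proof}
We compose two passages.

\emph{From $\{x=\sg x_0\}$ to $\{y=\sg x_0\}$.} This passage takes time $2s_0+O(\eps)$ and depends smoothly on $(\theta,J,\eps)$. It adds $2s_0\nu(I_0)+O_l(\eps)$ to the angles. Let $\tilde H_1$ be the coefficient of $\eps$ in $\cH\circ\Phi_\eps$. The passage changes $Y$ by $-\mathcal M_\sg+O_l(\eps)$, where
$$
\mathcal M_\sg(I_0,\theta)=\pa_\theta\int_{-s_0}^{s_0}\tilde H_1(\Gamma_\sg(s),I_0,\theta+s\nu(I_0))\,ds .
$$
The function $\tilde H_1$ is constant on $U\cap\{xy=0,\ I=I^*\}$. So for $I_0=I^*$ the integral differs by a constant from the Melnikov potential of $\tilde H_1$, which is $M_\sg$.

\emph{From $\{y=\sg x_0\}$ to $\{|x|=x_0\}$.} First drop $\mathcal R_\eps$. Then $J$ and $xy$ are constant, and $g_\eps(xy,I)=\eps W'$. Hence $xy=\eps W'(1+O_l(\eps))$, and the sign of $x$ is $\sg\operatorname{sgn}W'$. We have $\dot x=(1+O_l(\eps))x$ and $\dot\theta=\nu(I_0)+O_l(\eps)$. The passage takes time
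$$
\log\frac{x_0^2}{\eps|W'|}+O_l(\eps\al).
$$
Since $2s_0+\log x_0^2=\log32$, this gives \eqref{smT}.

Now restore $\mathcal R_\eps$, multiplied by a smooth cutoff in the variables $xy/\sqrt\eps$ and $(I-I^*)/\sqrt\eps$. The cutoff equals one when both are at most $1$ in norm, and zero when either exceeds $2$. The product is $O_{l+2}(\eps^{N/2-l-2})$. The passage lasts at most $\al+O(1)$. By Gronwall's inequality, errors and their derivatives up to order $l$ are amplified during this time by $O(\eps^{-C_l})$, with $C_l$ independent of $N$. For large $N$ the passage therefore changes by $O_l(\eps^2)$.

Let $\cS$ be the composition, using the cut-off Hamiltonian in the second passage. Under the hypothesis of (i) the cutoff equals one along the orbit, which proves (i). On each section the Liouville form equals $J\cdot d\theta$ up to an exact form. So both passages are exact symplectic.
\end{proof}

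\subsection{From the section to the measure $\mu_\eps$}

Call a Borel set $\cG$ of triples $(\sg,\theta,W)$ \emph{filled} if the points of the section with
$$
(\sg,\theta,W)\in\cG,\qquad|I-I^*|\le\eps^{3/4}
$$
belong to $\cK_\eps$, except for a set of $d\theta\,dI\,dW$-measure at most $\eps^{d+1}$. Define
$$
\Theta_R(W)=\frac{\arccosh\big(R^2/(2|W|)\big)}{\pi R^2(2\pi)^n}\qquad\text{for }0<|W|<R^2/2,
$$
and $\Theta_R=0$ otherwise. Each of the four choices of $\sg$ and $\operatorname{sgn}W$ has mass $1/4$ for the measure $\Theta_R\,d\theta\,dW$.

\begin{lem}\label{ball}
If $\cG_\eps\subset\{1/C_0\le|W|\le C_0\}$ is filled, then
$$
\mu_\eps(\cK_\eps)\ge\int_{\cG_\eps}\Theta_R(W)\,d\theta\,dW-o(1).
$$
\end{lem}

\begin{proof}
Describe a point near the saddle by its next intersection $(\sg,\theta,I,W)$ with the section and by the time $s$ needed to reach it. In these coordinates Lebesgue measure is $\eps\,d\theta\,dI\,dW\,ds$.

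Fix $(\sg,\theta,W)\in\cG_\eps$. Points of $\mathcal D_\eps$ have $I=I^*+O(\eps)$, and
$$
p^2+q^2=(1+o(1))\,2\eps|W|\cosh2(s-s_1),
$$
where $s_1=\log(x_0/\sqrt{\eps|W|})$. So the condition $p^2+q^2\le R^2\eps$ confines $s$ to an interval of length $\arccosh(R^2/(2|W|))$, up to $o(1)$.

Fix $s$ in this interval. The original action of the point is $I+O(\eps)$. Its derivative in $I$ is $\id+O(\eps\al)$, because $\Phi_\eps$ is $O(\eps)$-close to the identity in $C^1$ and the derivative of the angles in $I$ is $O(\al)$. So the set of $I$ for which the original action lies in the ball $B_\eps(I^*)$ has volume $(1+o(1))|B_\eps|$.

Integrate over $\cG_\eps$ and divide by $|\mathcal D_\eps|=\pi R^2\eps\,|B_\eps|(2\pi)^n$. The exceptional set contributes $O(\eps^{d+2})=o(|\mathcal D_\eps|)$ before the division. Since $\cK_\eps$ is invariant, the lemma follows.
\end{proof}

\section{KAM theory near a line of frequencies}\label{sec:kam}

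Let $T_a(\theta,z)=(\theta+a,z)$, and let
$$
D_n(\gamma,\tau)=\{\om\in\R^n:\ \dist(k\cdot\om,2\pi\Z)\ge\gamma|k|^{-\tau}\ \text{ for all }k\in\Z^n\setminus\{0\}\}.
$$
We use the KAM theorem with counterterms, in Herman's smooth form \cite{F}. See also \cite{Mo,P82}, and \cite[Theorem A]{P01} for the analytic case. It requires no twist.

\begin{thm}\label{herman}
Let $\gamma,\eta>0$ and $\tau>n$, and let $\mathcal O\subset\R^n$ and $\Pi$ be compact boxes. There are $l,\delta>0$ with the following property. Let $G_{\mathsf p}$, $\mathsf p\in\Pi$, be a smooth family of exact symplectic embeddings of $\T^n\times\{|z|\le1\}$ into $\T^n\times\R^n$. Suppose that $\|G-\id\|_{C^l}\le\delta$, derivatives in $\mathsf p$ included.

Then there are $C^1$ maps $A(\om,\mathsf p)$ and $K(\theta,\om,\mathsf p)$, defined for all $\om\in\mathcal O$ and $\eta$-close in $C^1$ to $\om$ and $(\theta,0)$ respectively, such that
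\begin{equation}\label{inv}
T_{A(\om,\mathsf p)}\circ G_{\mathsf p}\big(K(\theta,\om,\mathsf p)\big)=K(\theta+\om,\om,\mathsf p)
\qquad\text{whenever }\om\in D_n(\gamma,\tau).
\end{equation}
\end{thm}

In \cite{F} the theorem is stated for flows. A Hamiltonian close to $\om\cdot z$ has an invariant torus with Diophantine frequency $\om$ after a term $\lambda\cdot z$ is added to it. The torus and $\lambda$ depend smoothly on the Hamiltonian and, in the sense of Whitney, on $\om$.

The version above follows by suspension. Write $G_{\mathsf p}$ as the time-$2\pi$ map of a small Hamiltonian $P_{\mathsf p}(\theta,z,s)$ that vanishes for $s$ near $0$ and $2\pi$. Then $T_aG_{\mathsf p}$ is the period map of
$$
\frac{a\cdot z}{2\pi}+P_{\mathsf p}\Big(\theta-\frac{sa}{2\pi},z,s\Big).
$$
Apply the theorem for flows with frequency $(\om/2\pi,1)$, treating $(a,\mathsf p)$ as parameters in the second term. The last component of $\lambda$ vanishes, since $s$ has speed one. Finally solve $a=\om+2\pi\lambda(\om,a,\mathsf p)$ for $a$.

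The next proposition locates these tori in a very thin window of parameters.

\begin{prop}\label{line}
Fix $\gamma,\eta\in(0,1)$, $\tau_0>n$, $\Lambda\ge1$ and a compact interval $\cV$. Put $\Pi=[-\gamma,\gamma]^d\times\cV\times[2,3]$. There are $l,\delta,\kappa_0>0$ with the following property.

Let $0<\kappa\le\kappa_0$ and $a^*\in\R^n$, and let $\zeta=(\zeta',1)$ satisfy $|\zeta|\le\Lambda$. Consider a smooth family of exact symplectic maps
$$
F_{b,v,r}=T_{a^*+(b,0)+v\zeta}\circ G_{b,v,r},\qquad(b,v,r)\in\Pi,
$$
with $\|G-\id\|_{C^l}\le\delta$. Assume that for $b=0$ the angular component of $G-\id$ is everywhere within $\kappa$ of the line $\R\zeta$.

Then there are maps $K(\theta,b,v,r)$ and $\rho(v,r)$, $\eta$-close in $C^1$ to $(\theta,0)$ and $v$, and a Borel set $\cE\subset\Pi$, such that:
\begin{itemize}
\item[(i)] Every slice $\{r=\mathrm{const}\}$ of $\cE$ has measure at most $\kappa^{2n}$.
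\item[(ii)] Call $(v_1,r_1)$ \emph{good} if $a^*+\rho(v_1,r_1)\zeta\in D_n(2\gamma,\tau_0)$. Suppose that $(b,v,r)\in\Pi\setminus\cE$ is within $\kappa$ of $(0,v_1,r_1)$ for some good $(v_1,r_1)$. Then $K(\cdot,b,v,r)$ parametrizes an invariant torus of $F_{b,v,r}$ with Diophantine frequency.
\end{itemize}
\end{prop}

\begin{proof}
Reduce $a^*$ modulo $2\pi$. Apply Theorem \ref{herman} with a large box $\mathcal O$, with
$$
\tau=n+(2n+1)(\tau_0+2),
$$
and with $\eta$ replaced by a smaller number depending on $\Lambda$. Use the coordinates $(\beta,\rho)$ on the space of frequencies given by $\om=a^*+(\beta,0)+\rho\zeta$, and write $A=(A_\beta,A_\rho)$. Define $\Omega(b,v,r)$ and $\rho(v,r)$ by
$$
A(\Omega;\,b,v,r)=(b,v),\qquad A_\rho\big((0,\rho);\,0,v,r\big)=v .
$$
They are $C^1$-close to $(b,v)$ and $v$. Substitute $\om=\Omega$ in $K$. By \eqref{inv}, the resulting torus is invariant under $F_{b,v,r}$ whenever $\Omega\in D_n(\gamma,\tau)$.

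Let $(v_1,r_1)$ be good, and let $\om_1=(0,\rho(v_1,r_1))$ in the coordinates above. Then \eqref{inv} holds for $\om_1$ and $\mathsf p=(0,v_1,r_1)$. Average its angular component over $\theta$. This shows that $\om_1-A(\om_1,\mathsf p)$ is a mean of angular components of $G_{\mathsf p}-\id$. So it is within $\kappa$ of $\R\zeta$, and $|A_\beta(\om_1,\mathsf p)|\le C\kappa$. Also $A_\rho(\om_1,\mathsf p)=v_1$ by definition. Since $A(\cdot,\mathsf p)$ has a Lipschitz inverse, $|\Omega(0,v_1,r_1)-\om_1|\le C\kappa$. Therefore
$$
|\Omega(b,v,r)-\om_1|\le C\kappa
$$
for all parameters within $\kappa$ of $(0,v_1,r_1)$.

Put $k_*=\kappa^{-1/(\tau_0+2)}$. For these parameters, for $0<|k|\le k_*$ and small $\kappa$,
$$
\dist(k\cdot\Omega,2\pi\Z)\ge2\gamma|k|^{-\tau_0}-C|k|\kappa\ge\gamma|k|^{-\tau}.
$$
Let $\cE$ be the set of parameters at which $\dist(k\cdot\Omega,2\pi\Z)<\gamma|k|^{-\tau}$ for some $|k|>k_*$. Then (ii) holds. For fixed $r$, the map $(b,v)\mapsto\Omega$ is a diffeomorphism with bounded image and with Jacobian close to one. So the slice of $\cE$ has measure at most
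$$
C\sum_{|k|>k_*}|k|^{-\tau}\le Ck_*^{\,n-\tau}=C\kappa^{2n+1}\le\kappa^{2n}.\qedhere
$$
\end{proof}

We will apply this to $\cS^2$, with $\kappa$ comparable to $\eps^{2/3}$ and with $I_0=I^*+b/\bar\al$, where $\bar\al$ is comparable to $\al$. The tori in (ii) then have $|I-I^*|\ll\sqrt\eps$. By Lemma \ref{sm}(i) they generate invariant tori of the true flow, on which $I$ varies by $O(\eps)$. Hence they lie in $\cK_\eps$. The next lemma turns them into a filled set.

\begin{lem}\label{fill}
Let $\cJ$ be a fixed compact interval and $\eta>0$ a small number. Let $(\vartheta,\varsigma)$, with $\vartheta\in\T^n$ and $\varsigma$ in the $\eta$-neighbourhood of $\cJ$, be coordinates on a part of the $(\theta,W)$-space, with Jacobian bounded above and below. Put $\beta=\bar\al(I-I^*)$. Suppose that a map
$$
\Psi:\T^n\times[-\gamma,\gamma]^d\times\cJ\to\Sigma_\sg,
$$
written in the coordinates $(\vartheta,\beta,\varsigma)$, is $\eta$-close to the identity in $C^1$. Suppose also that its $\beta$-component is $b+O(\eps\al)$.

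Let $\cJ'\subset\cJ$ be closed. Assume that $\Psi(\T^n,b,\varsigma)\subset\cK_\eps$ for all $(b,\varsigma)$ within $\kappa$ of $\{0\}\times\cJ'$, outside a set of measure $O(\kappa^{2n})$. Then there is a filled set of $(\vartheta,\varsigma)$-measure at least $(1-C\eta)(2\pi)^n|\cJ'|-o(1)$.
\end{lem}

\begin{proof}
Remove from $\cJ'$ the points within $\kappa$ of $\pa\cJ$. Let $\cG$ be the projection of $\Psi(\T^n\times\{0\}\times\cJ')$ to the coordinates $(\vartheta,\varsigma)$. The composition of $\Psi(\cdot,0,\cdot)$ with this projection is $C^1$-close to the identity, which gives the bound on the measure.

Take a point that projects to $\cG$ and has $|I-I^*|\le\eps^{3/4}$. It is within $O(\al\eps^{3/4})\ll\kappa$ of $\Psi(\T^n\times\{0\}\times\cJ')$. So it equals $\Psi(\vartheta,b,\varsigma)$ with $(b,\varsigma)$ within $\kappa$ of $\{0\}\times\cJ'$. The exceptional parameters give a set of measure $O(\kappa^{2n})=O(\eps^{4n/3})$, which is less than $\eps^{d+1}$.
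\end{proof}

\section{Analysis of the tori of each type}\label{sec:tori}

In this section the constants in $O_l(\cdot)$ are independent of $H_1$ and of the Diophantine constants of $I^*$, except in terms that tend to zero with $\eps$. The order $N$ of the normal form is chosen after $l$, and $\eps$ is chosen last.

\subsection{Rotational tori}

\begin{prop}\label{rot}
For every $\eta>0$ there is $v_*>0$ with the following property. Given $\gamma\in(0,1)$, $\tau_0>n$ and $\Lambda$, there are $l,\delta>0$ such that, if $I^*$ is Diophantine, $|\nu^*|\le\Lambda$ and $\|\pa_\theta M_\pm(I^*,\cdot)\|_{C^l}\le\delta R^2$, then
$$
\mu_\eps(\cK_\eps)\ge1-\eta-CB(\al)-o(1).
$$
Here $C$ is an absolute constant and
$$
B(\al)=\big|\{\rho\in2(\al-\log R^2)+[-1,v_*+1]:\ \rho\nu^*\notin D_n(2\gamma,\tau_0)\}\big|.
$$
If the bound is assumed only for $M_+$, the conclusion holds with $1/4$ in place of $1$.
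\end{prop}

\begin{proof}
Put $\varsigma=2\log(R^2/|W|)$. In the variables $(\theta,\varsigma)$, the measure $\Theta_R\,d\theta\,dW$ has a bounded density that is independent of $R$ and supported in $\{\varsigma>0\}$. Choose $v_*$ so that $\{\varsigma>v_*\}$ has total mass less than $\eta/2$.

Fix $\sg$ and a sign of $W$. For $|b|\le\gamma$ and $v\in\cV=[0,v_*]$, put
$$
I_0=I^*+\frac b{2\al},\qquad W_0=\pm R^2e^{-v/2},\qquad Y=(0,-W_0)+\sqrt\delta\,R^2z,\quad|z|\le1 .
$$
For small $\delta$, the sign of $W$ does not change during two iterations. So $\cS^2$ maps this domain into $\Sigma_\sg$.

We have $\mathcal M_\sg(I_0,\theta)=\pa_\theta M_\sg(I^*,\theta)+o_l(1)$. Also, the derivatives of $\al\nu(I_0)$ in $b$ are bounded. Hence \eqref{WY}, \eqref{smY} and \eqref{smT} give, in the coordinates $(\theta,z)$,
$$
\cS^2=T_{a^*+(b,0)+v\nu^*}\circ G,\qquad a^*=2(\al-\log R^2)\nu^*,\qquad G-\id=O_l(\sqrt\delta)+o_l(1).
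$$
The constant in $O_l$ depends only on $l$, $v_*$ and $\Lambda$. By \eqref{smT}, for $b=0$ the angular component of $G-\id$ is within $O(\eps\al)$ of $\R\nu^*$.

So for small $\delta$, Proposition \ref{line} applies with $\zeta=\nu^*$, $\kappa=\eps^{2/3}$ and an arbitrarily small closeness constant $\eta_1$. The parameter $r$ plays no role, and we fix it. The set $\cJ'$ of good $v$ satisfies $|\cV\setminus\cJ'|\le2B(\al)$.

Let $\Psi(\theta,b,v)$ be the point of $\Sigma_\sg$ given by $K(\theta,b,v)$. Its coordinate $\beta=2\al(I-I^*)$ is $b+O(\eps\al)$ in $C^1$. By \eqref{WY}, its coordinate $\varsigma$ is $v+O(\eta_1)+o(1)$ in $C^1$. Lemma \ref{fill} gives a filled set that covers $\T^n\times\cV$ up to measure $(2\pi)^n\big(2B(\al)+O(\eta_1)+o(1)\big)$.

Choose $\eta_1$ small, add the four cases, and apply Lemma \ref{ball}. The case $\sg=+$, $W>0$ involves only $M_+$, which proves the last statement.
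\end{proof}

\begin{proof}[Proof of Theorem \ref{wide}]
Take $\tau_0=\tau^*+n+1$. By Lemma \ref{res}(i), $B(\al)\le C\gamma(v_*+2+1/\gamma^*)$ for every $\al$. Apply Proposition \ref{rot} with $\eta/2$ in place of $\eta$ and with $\gamma$ small.
\end{proof}

\subsection{Elliptic orbits of the planar separatrix map}

Let $m$ be a smooth $2\pi$-periodic function with mean zero. Consider the area-preserving map
$$
f_a(t,W)=(t+a-\log W',\ W'),\qquad W'=W+m(t)>0 .
$$
Elliptic orbits are usually obtained by unfolding a quadratic homoclinic tangency, as in \cite{Du}, which needs a genericity assumption. We avoid it by a variant of the classical mountain climbing argument.

\begin{lem}\label{ell}
Suppose that $m\not\equiv0$, and let $w>0$. There are an integer $j$, an interval $\mathcal A$ and a smooth family of points $P_a=(t_a,W_a)$, $a\in\mathcal A$, such that
$$
f_a^2(P_a)=P_a+(2\pi j,0),\qquad0<W_a<w .
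$$
The matrix $Df_a^2(P_a)$ is elliptic, and its trace has nonzero derivative in $a$.
\end{lem}

\begin{proof}
\emph{Step 1: orbits of period two.} Suppose that $m(t_1)=-m(t_2)>0$, and let $j$ be so large that $\Delta=2\pi j+2(t_1-t_2)>0$. Put
\begin{equation}\label{per}
W_1=\frac{m(t_1)}{e^\Delta-1},\qquad W_2=e^\Delta W_1,\qquad a=t_2-t_1+\log W_2 .
\end{equation}
Substitution shows that $f_a$ maps $(t_1,W_1)$ to $(t_2,W_2)$, and maps this point to $(t_1+2\pi j,W_1)$. With $k_i=m'(t_i)$, the trace of $Df_a^2$ is
\begin{equation}\label{tr}
\operatorname{tr}=2-(k_1+k_2)\Big(\frac1{W_1}+\frac1{W_2}\Big)+\frac{k_1k_2}{W_1W_2}.
\end{equation}

\emph{Step 2: a steep level.} There are arbitrarily small $c>0$ such that $|m'|>2c$ on the set $\{|m|=c\}$. Indeed, the values $c\in[c_0/2,c_0]$ for which this fails lie in the image under $|m|$ of the set $\{0<|m|\le c_0,\ |m'|\le2c_0\}$. This image has measure at most
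$$
2c_0\,\big|\{t\in\T:\ 0<|m(t)|\le c_0\}\big|=o(c_0).
$$
Fix such a value $c<\min(\max m,-\min m)$. Let $I_1$ and $I_2$ be components of $\{m\ge c\}$ and $\{m\le-c\}$ in $\R$. They are compact intervals, $|m|>c$ in their interiors, and $m'$ has opposite signs at the two ends of each. So the product $k_1k_2$ has opposite signs at adjacent corners of the rectangle $I_1\times I_2$.

\emph{Step 3: a continuum of orbits.} Let $Z(t_1,t_2)=m(t_1)+m(t_2)$. Apart from the corners, $Z>0$ on the two sides $t_2\in\pa I_2$, and $Z<0$ on the other two sides. For a small positive regular value of $Z$, the level set meets the boundary of the rectangle transversally, in exactly four points, one near each corner. It therefore contains two disjoint arcs that join these points in pairs. Disjoint arcs cannot join the two diagonal pairs, so each arc joins neighbourhoods of adjacent corners.

Let the regular value tend to zero and take a Hausdorff limit along a subsequence. We obtain a compact connected set $\mathcal C\subset\{Z=0\}$ that contains two adjacent corners.

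For large $j$, formula \eqref{per} gives an orbit with $W_1<w$ for each point of $\mathcal C$, and this orbit depends continuously on the point. At a corner, as $j\to\infty$, we have $W_1\to0$ and $W_2\to c$. By \eqref{tr},
$$
W_1\operatorname{tr}\ \longrightarrow\ \frac{k_1k_2}{c}\Big(1-\frac c{k_1}-\frac c{k_2}\Big).
$$
This limit has the sign of $k_1k_2$, by Step 2. So for large $j$ the trace is above $2$ at one point of $\mathcal C$ and below $-2$ at another. Hence it takes every value in $(-2,2)$ on $\mathcal C$.

\emph{Step 4: a moving multiplier.} By the implicit function theorem, the solutions $(a,P)$ of $f_a^2(P)=P+(2\pi j,0)$ with trace in $(-2,2)$ form a one-dimensional manifold, locally parametrized by $a$. By Sard's theorem the trace has a regular value in $(-2,2)$ on this manifold. By Step 3 this value is attained at an orbit with $W_1<w$. Take a small arc of the manifold through that orbit.
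\end{proof}

\subsection{Island tori}

\begin{prop}\label{isl}
Let $M_0\in C^\infty(\T)$ and $R>0$. There are $l,\delta,c>0$ such that, for every smooth $H_1$, almost every $I^*\in[-1,1]^d$ satisfying
$$
\|M_+(I^*,\varphi,t)-M_0(t)\|_{C^{l+1}(\T^n)}\le\delta
$$
is $c$-trapping.
\end{prop}

\begin{proof}
We may assume that $I^*$ is Diophantine with $\tau^*=n$. Put $\tau_0=2n+1$.

Suppose first that $M_0$ is constant. Apply the last statement of Proposition \ref{rot} with $\eta=1/20$. By Lemma \ref{res}(i), the mean of $B(\al)$ over a long interval is at most $C\gamma(v_*+2)+o(1)$, with $C$ independent of $I^*$. Fix $\gamma$ small. By Chebyshev's inequality, $\mu_\eps(\cK_\eps)\ge1/8$ for a set of $\al$ of lower density at least $1/2$.

From now on assume that $m=M_0'\not\equiv0$.

\emph{Step 1: constants.} Apply Lemma \ref{ell} with $w=R^2/8$, and shrink $\mathcal A$ to a short compact interval. In suitable linear symplectic coordinates centred at $P_a$, smooth in $a$, the matrix $Df_a^2(P_a)$ is the rotation by an angle $v=v(a)$. The map $a\mapsto v$ is a diffeomorphism of $\mathcal A$ onto an interval $\cV$. Let $(\phi,\lambda^2\varsigma)$ be the angle and action of these coordinates, where $\lambda>0$ is a small scale. Thus
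$$
-dt\wedge dW=\lambda^2\,d\phi\wedge d\varsigma .
$$

Fix $\gamma$ so small that $D_d(2\gamma,\tau_0)$ has positive measure, and that the following holds. For each $\om'\in D_d(2\gamma,\tau_0)$, the set of $\rho$ within distance $1$ of $\cV$ with $(\om',\rho)\notin D_n(2\gamma,\tau_0)$ has measure at most $|\cV|/8$. This is possible by Lemma \ref{res}(ii).

By Lemma \ref{res}(iii), for almost every $I^*$ the integers $\ell$ with
\begin{equation}\label{goodl}
2\pi QI^*\in D_d(2\gamma,\tau_0),\qquad Q=2\ell+j,
\end{equation}
have positive upper density. Fix a large $\ell$ of this kind. Our parameters are $b\in[-\gamma,\gamma]^d$, $v=v(a)\in\cV$ and $r\in[2,3]$, and we put
$$
\al=2\pi\ell+a,\qquad I_0=I^*+\frac b{2\pi Q},\qquad\kappa=e^{-4\pi\ell/3}.
$$
So $\eps$ varies with $v$ by a bounded factor, and $\kappa$ is comparable to $\eps^{2/3}$.

\emph{Step 2: the map near the elliptic orbit.} On $\Sigma_+$, for $t$ near $t_a$, put
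$$
\xi=\varphi-I_0t\in\T^d,\qquad u=(Y_1,\dots,Y_d),\qquad\hat W=-\nu(I_0)\cdot Y .
$$
Then $Y\cdot d\theta=u\cdot d\xi-\hat W\,dt$, and $\hat W=W+O_l(\eps)$.

Near the periodic orbit $W$ stays positive, so only $M_+$ is involved. By \eqref{smT}, the quantity $\varphi-I_0t$, computed on the universal cover, changes by $O_l(\eps\al)$ in each step. After two steps $t$ has increased by about $2\pi Q$, which we subtract. Hence $\cS^2$ is given by
\begin{align}
\xi''&=\xi+2\pi QI^*+b+O_l(\eps\al),\label{xi}\\
u''&=u+O_l(\delta)+o_l(1),\label{u}\\
(t'',\hat W'')&=f_a^2(t,\hat W)-(2\pi j,0)+O_l(\delta)+o_l(1).\label{tW}
\end{align}
Here we used that the intermediate angle has bounded derivatives in $b$ and $v$.

Apply the coordinates $(\phi,\varsigma)$ to $(t,\hat W)$, and put $z=(u/\lambda^2,\ \varsigma-r)$, $|z|\le1$. In the coordinates $((\xi,\phi),z)$ the map is exact symplectic. Indeed, the new cycle given by $\phi$ bounds a disc on which $\cS^2$ is defined. With $a^*=(2\pi QI^*,0)$ and $\zeta=(0,1)$, we get
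$$
\cS^2=T_{a^*+(b,0)+v\zeta}\circ G,\qquad G-\id=O_l(\lambda+\delta/\lambda^2)+o_l(1).
$$
By \eqref{xi}, the $\xi$-component of $G-\id$ is $O(\eps\al)\ll\kappa$. Choose a small absolute $\eta$, take $l$ from Proposition \ref{line}, choose $\lambda$ small, and then choose $\delta$ small. That proposition now applies for all large $\ell$.

\emph{Step 3: the choice of $\eps$.} By \eqref{goodl} and the choice of $\gamma$, for each $r$ the set of $v$ such that $(v,r)$ is not good has measure at most $|\cV|/4$. Also $|\cE|\le\kappa^{2n}$. By Fubini's theorem and Chebyshev's inequality, there is a set of $v$ of measure at least $|\cV|/4$ for which both of the following hold:
\begin{itemize}
\item the set $\cJ'$ of $r\in[2,3]$ such that $(v,r)$ is good has measure at least $1/2$;
\item the slice of $\cE$ at this $v$ has measure at most $4\kappa^{2n}/|\cV|$.
\end{itemize}
Fix such a $v$. This fixes $\eps$.

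Apply Lemma \ref{fill} with $\bar\al=2\pi Q$, $\cJ=[2,3]$ and $\vartheta=(\varphi-I^*t,\phi)$, where $(\phi,\varsigma)$ are now applied to $(t,W)$. These coordinates differ from those of Step 2 by $o(1)$ in $C^1$. So the map $\Psi$ defined by $K$ satisfies the hypotheses of that lemma.

We obtain a filled set of $d\theta\,dW$-measure at least $(2\pi)^n\lambda^2/4$. For small $\lambda$ it lies in a fixed compact part of $\{0<W\le R^2/4\}$. Since $\arccosh2>1$, Lemma \ref{ball} gives
$$
\mu_\eps(\cK_\eps)\ge c:=\frac{\lambda^2}{4\pi R^2}.
$$
For each large $\ell$ satisfying \eqref{goodl}, this holds for a set of $a\in\mathcal A$ whose measure is bounded below. These values of $\al=2\pi\ell+a$ have positive upper density.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $H_1$ be independent of $I$. Choose $k\in\Z^d$ with $I^*-k\in[-1,1]^d$. The change of variables $(I,\varphi)\mapsto(I-k,\varphi-kt)$ takes \eqref{H} to a system of the same form, with perturbation $H_1(p,q,\varphi+kt,t)$. It respects $\mu_\eps$ and $\cK_\eps$. The new Melnikov potential at the action $I^*-k$ is $M_+(I^*,\varphi+kt,t)$.

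(a) Let $M_0(t)$ be the Melnikov potential, on $\Gamma_+$, of the $\varphi$-average of $H_1$. It does not depend on $I$. By Lemma \ref{mel}, for $I^*\in\mathcal I_L$ the new potential is within $C/L$ of $M_0$ in $C^{l+1}$. For large $L$, Proposition \ref{isl} applies.

(b) Let $M_0$ be the Melnikov potential of $f$. Increase $l$ as required by Lemma \ref{mel}. Then, for all $I^*$, the new potential is within $C\|g\|_{C^l}$ of $M_0$ in the norm needed for Proposition \ref{isl}, which therefore applies.

(c) Large $I^*$ are covered by (a). For Arnold's example,
$$
M_+=-A(I)\cos\varphi-A(1)\cos t,\qquad A(I)=\frac{2\pi I}{\sinh(\pi I/2)},\qquad A(0)=4 .
$$
For $|I^*|\le\delta$ we repeat the proof of Proposition \ref{isl} with $M_0=-A(1)\cos t$. The term $A\cos\varphi$ enters $W'$ with the factor $I_0$. So \eqref{xi} and \eqref{tW} are unchanged. The two kicks occur at $\varphi=\xi+I_0\,O(1)$ and at $\varphi=\xi+2\pi\ell I_0+I_0\,O(1)+o(1)$. Hence \eqref{u} becomes
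$$
u''=u+\psi(\xi,b)+O_l(\delta)+o_l(1),\qquad\psi=-4\sin\xi-4\sin(\xi+2\pi\ell I_0).
$$
By \eqref{goodl}, $\dist(2\pi QI^*+b,2\pi\Z)\ge\gamma$ for $|b|\le\gamma$. So the equation
$$
\chi(\xi+2\pi QI^*+b,\ b)-\chi(\xi,b)=\psi(\xi,b)
$$
has a solution that is a first harmonic in $\xi$ and is bounded in $C^l$ uniformly in $\ell$. Replacing $u$ by $u-\chi(\xi,b)$ is an exact symplectic change of variables, and it restores \eqref{u}. The rest of the proof is the same. \qed

\appendix

\section{Measure of the resonant sets}\label{app:res}

\begin{lem}\label{res}
Let $\gamma\in(0,1)$ and let $\cJ$ be an interval. The constant $C$ below depends only on $n$.
\begin{itemize}
\item[(i)] If $I^*$ is Diophantine with constants $\gamma^*,\tau^*$, and $\tau_0=\tau^*+n+1$, then
$$
|\{\rho\in\cJ:\ \rho\nu^*\notin D_n(2\gamma,\tau_0)\}|\le C\gamma\,(|\cJ|+1/\gamma^*).
$$
\item[(ii)] If $\tau_0\ge n+1$ and $\om'\in D_d(2\gamma,\tau_0)$, then
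$$
|\{\rho\in\cJ:\ (\om',\rho)\notin D_n(2\gamma,\tau_0)\}|\le C\gamma\,(|\cJ|+1).
$$
\item[(iii)] Let $D\subset\T^d$ have positive measure, and let $j\in\Z$. For almost every $I$, the integers $\ell>0$ with $2\pi(2\ell+j)I\in D$ have positive upper density.
\end{itemize}
\end{lem}

\begin{proof}
For $\lambda\ne0$, $c\in\R$ and $e>0$, we have
$$
|\{\rho\in\cJ:\ \dist(\lambda\rho+c,2\pi\Z)<e\}|\le e\,(|\cJ|+4/|\lambda|).
$$
Take $e=2\gamma|k|^{-\tau_0}$ and sum over $k$. With $\lambda=k\cdot\nu^*$ this gives (i). With $\lambda=k_n$ it gives (ii), because the vectors with $k_n=0$ impose no condition on $\rho$.

For (iii), let $u_N(I)$ be the proportion of those $\ell\le N$ for which $2\pi(2\ell+j)I\in D$. By the Riemann--Lebesgue lemma, $u_N$ converges weakly in $L^2(\R^d/\Z^d)$ to the constant $|D|/(2\pi)^d$. Since $0\le u_N\le1$, Fatou's lemma on arbitrary measurable sets shows that $\limsup u_N$ is at least this constant almost everywhere.
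\end{proof}

\section{Melnikov potentials at large actions}\label{app:mel}

\begin{lem}\label{mel}
For every $l$ there are $l'$ and $C$ with the following property. Let $H_1$ be independent of $I$, let $\|H_1\|$ be its $C^{l'}$ norm on $\{|p|\le2\}$, and let $M_0(t)$ be the Melnikov potential of its $\varphi$-average on $\Gamma_+$. Let $k\in\Z^d$ and $I-k\in[-1,1]^d$, and put $\tilde M(\varphi,t)=M_+(I,\varphi+kt,t)$. Then $\|\tilde M\|_{C^l}\le C\|H_1\|$. If $I\in\mathcal I_L$, then also
$$
\|\tilde M-M_0\|_{C^l}\le C\|H_1\|/L .
$$
\end{lem}

\begin{proof}
Let $H_{j,j_0}(p,q)$ be the Fourier coefficients of $H_1$ in $(\varphi,t)$. Those of $M_+$ are
$$
M_{j,j_0}=\int_\R\big[H_{j,j_0}(\Gamma_+(s))-H_{j,j_0}(0,0)\big]\,e^{i(j\cdot I+j_0)s}\,ds .
$$
The bracket decays exponentially in $s$, together with its derivatives. Put
$$
X_{j,j_0}=(1+|j|)(1+|j_0|)(1+|j\cdot I+j_0|).
$$
For large $l'$, integration by parts in $\varphi$, $t$ and $s$ gives $|M_{j,j_0}|\le C\|H_1\|\,X_{j,j_0}^{-l-n-2}$.

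In $\tilde M$ this coefficient multiplies the harmonic $(j,\,j_0+j\cdot k)$, whose norm is at most $CX_{j,j_0}$. So it contributes at most $C\|H_1\|X_{j,j_0}^{-n-2}$ to the $C^l$ norm. The sum of $X_{j,j_0}^{-n-1}$ is bounded uniformly in $I$, which gives the first bound.

The terms with $j=0$ add up to $M_0$. If $j\ne0$ and $I\in\mathcal I_L$, then either $|j|>L$ or $|j\cdot I|\ge L$. In both cases $X_{j,j_0}\ge L$, which gives the second bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arn} V. I. Arnold, Instability of dynamical systems with several degrees of freedom, \emph{Soviet Math. Dokl.} 5 (1964), 581--585.

\bibitem{BC} L. Biasco, L. Chierchia, Singular KAM theory, arXiv:2309.17041.

\bibitem{CG} M. Capi\'nski, M. Gidea, Arnold diffusion, quantitative estimates and stochastic behavior in the three-body problem, arXiv:1812.03665.

\bibitem{CGK} O. Castej\'on, M. Guardia, V. Kaloshin, Random iteration of cylinder maps and diffusive behavior away from resonances, arXiv:1705.09571.

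\bibitem{CK} O. Castej\'on, V. Kaloshin, Random iteration of maps on a cylinder and diffusive behavior, arXiv:1501.03319.

\bibitem{CY} C.-Q. Cheng, J. Yan, Existence of diffusion orbits in a priori unstable Hamiltonian systems, \emph{J. Differential Geom.} 67 (2004).

\bibitem{CGa} L. Chierchia, G. Gallavotti, Drift and diffusion in phase space, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 60 (1994).

\bibitem{Ch} B. V. Chirikov, A universal instability of many-dimensional oscillator systems, \emph{Phys. Rep.} 52 (1979).

\bibitem{CV} Y. Colin de Verdi\`ere, J. Vey, Le lemme de Morse isochore, \emph{Topology} 18 (1979).

\bibitem{DLS} A. Delshams, R. de la Llave, T. M. Seara, A geometric mechanism for diffusion in Hamiltonian systems overcoming the large gap problem, \emph{Mem. Amer. Math. Soc.} 179 (2006).

\bibitem{Du} P. Duarte, Plenty of elliptic islands for the standard family of area preserving maps, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11 (1994).

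\bibitem{FK} B. Fayad, R. Krikorian, Herman's last geometric theorem, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).

\bibitem{F} J. F\'ejoz, D\'emonstration du `th\'eor\`eme d'Arnold' sur la stabilit\'e du syst\`eme plan\'etaire (d'apr\`es Herman), \emph{Ergodic Theory Dynam. Systems} 24 (2004), 1521--1582.

\bibitem{GKMR} M. Guardia, V. Kaloshin, P. Mart\'in, P. Roldan, Stochastic behavior along mean motion resonances in the restricted planar 3-body problem, arXiv:2603.19894.

\bibitem{GKZ} M. Guardia, V. Kaloshin, J. Zhang, A second order expansion of the separatrix map for trigonometric perturbations of a priori unstable systems, arXiv:1503.08301.

\bibitem{KZZ} V. Kaloshin, J. Zhang, K. Zhang, Normally hyperbolic invariant laminations and diffusive behaviour for the generalized Arnold example away from resonances, arXiv:1511.04835.

\bibitem{MS} J.-P. Marco, D. Sauzin, Wandering domains and random walks in Gevrey near-integrable systems, \emph{Ergodic Theory Dynam. Systems} 24 (2004).

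\bibitem{MNT} A. Medvedev, A. Neishtadt, D. Treschev, Lagrangian tori near resonances of near-integrable Hamiltonian systems, \emph{Nonlinearity} 28 (2015), 2105--2130.

\bibitem{Mo} J. Moser, Convergent series expansions for quasi-periodic motions, \emph{Math. Ann.} 169 (1967).

\bibitem{NST} A. Neishtadt, V. Sidorenko, D. Treschev, Stable periodic motions in the problem on passage through a separatrix, \emph{Chaos} 7 (1997).

\bibitem{P82} J. P\"oschel, Integrability of Hamiltonian systems on Cantor sets, \emph{Comm. Pure Appl. Math.} 35 (1982).

\bibitem{P01} J. P\"oschel, A lecture on the classical KAM theorem, \emph{Proc. Sympos. Pure Math.} 69 (2001).

\bibitem{ST} C. Sim\'o, D. Treschev, Stability islands in the vicinity of separatrices of near-integrable symplectic maps, \emph{Discrete Contin. Dyn. Syst. Ser. B} 10 (2008).

\bibitem{T98} D. Treschev, Width of stochastic layers in near-integrable two-dimensional symplectic maps, \emph{Physica D} 116 (1998).

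\bibitem{T02} D. Treschev, Multidimensional symplectic separatrix maps, \emph{J. Nonlinear Sci.} 12 (2002).

\bibitem{T04} D. Treschev, Evolution of slow variables in a priori unstable Hamiltonian systems, \emph{Nonlinearity} 17 (2004).

\bibitem{ZF} G. M. Zaslavskii, N. N. Filonenko, Stochastic instability of trapped particles and conditions of applicability of the quasi-linear approximation, \emph{Soviet Phys. JETP} 27 (1968).

\end{thebibliography}

\end{document}
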